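\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{claim}{\par\medskip\noindent{\bf Claim}\ \it}{\par\medskip}
\newenvironment{proof}{\par\noindent{\bf Proof}\ }{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Fuglede--Kadison determinants, Lyapunov exponents and the volume of a typical mapping torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
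\maketitle

\begin{abstract}
We determine the ratio of the hyperbolic volume of a typical pseudo-Anosov mapping torus to the logarithm of the dilatation. On a closed surface of genus $g$, with mapping classes ordered by dilatation, the ratio tends to $5\pi(g-1)/3$. There is a similar formula for every ergodic $\SL_2(\R)$-invariant measure on a stratum of quadratic differentials, and it depends only on the stratum. The proof expresses the volume as a Fuglede--Kadison determinant and then, following Deninger, as a sum of Lyapunov exponents. We also lower the constant in the Kojima--McShane inequality from $3\pi$ to $\pi$. By the first result it cannot be lowered below $5\pi/6$.
\end{abstract}

\section{Introduction}\label{s1}

A pseudo-Anosov mapping class $\varphi$ of an oriented surface $S$ of finite type has two basic numerical invariants: its dilatation $\lambda(\varphi)$ and the hyperbolic volume of its mapping torus $M_\varphi$. Kin, Kojima and Takasawa \cite{KKT} studied the ratio $\vol M_\varphi/\log\lambda(\varphi)$ both theoretically and by experiment. It can be arbitrarily small. Kojima and McShane \cite{KM} and Brock and Bromberg \cite{BB} proved that it is at most $3\pi|\chi(S)|$.

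How large is the volume for a typical $\varphi$? Dunfield and Thurston \cite{DT} predicted linear growth of the volume for random Heegaard splittings. Viaggi \cite{V} proved a law of large numbers for these and for mapping tori of random walks. His constant is defined by a limit. As far as I know, no such constant has been computed in any model of typical mapping classes, not even for the once-punctured torus.

We solve this problem for mapping classes ordered by dilatation, that is, for closed geodesics of moduli space ordered by length. If $S$ is closed of genus $g\ge2$, then outside a set of density zero
\begin{equation}\label{e1}
\frac{\vol M_\varphi}{\log\lambda(\varphi)}\longrightarrow\frac{5\pi}{3}(g-1)\;.
\end{equation}
More generally, let $\nu$ be an ergodic $\SL_2(\R)$-invariant probability measure on a stratum of quadratic differentials. Let $d_j$ be the orders of the zeros in $S$ and $e_i\ge-1$ the orders at the punctures. Along every sequence of closed Teichm\"uller orbits which equidistributes to $\nu$ we have
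\begin{equation}\label{e2}
\frac{\vol M_\varphi}{\log\lambda(\varphi)}\longrightarrow
\frac{\pi}{4}\Big(\sum_j\frac{d_j(d_j+4)}{d_j+2}+\sum_i(e_i+2)\Big)\;,
\end{equation}
see theorems \ref{t8} and \ref{t10} and corollary \ref{t11}. The limit is the same for the Masur--Veech measure of a stratum and for every Teichm\"uller curve in it. For the once-punctured torus it is $\pi/2$. In theorem \ref{t12} we complement this by the inequality
\begin{equation}\label{e3}
\vol M_\varphi\le\pi\,|\chi(S)|\log\lambda(\varphi)\;,
\end{equation}
valid for all $\varphi$. By \eqref{e1} the best constant in \eqref{e3} is at least $5\pi/6$. We do not determine its exact value.

The proof of \eqref{e2} starts from an idea of Deninger \cite{De}. For a matrix cocycle $A$ over an ergodic automorphism $U$, he showed that the logarithm of the Fuglede--Kadison determinant of $1-AU$ is the sum of the positive Lyapunov exponents of $A$. His tools were an invariant flag, the rotation invariance of a Brown measure, and the theory of Haagerup and Schultz. By L\"uck and Schick \cite{LS}, the number $\vol M_\varphi/6\pi$ is the logarithm of such a determinant, where $A$ is the action of $\varphi$ on the $L^2$-cohomology of the universal cover of $S$. The volume is therefore a sum of Lyapunov exponents for an infinite-dimensional Kontsevich--Zorich cocycle. We approximate this cocycle by those of finite covers, for which Eskin, Kontsevich and Zorich \cite{EKZ} computed the sum of the exponents. Their formula has a local term and a Siegel--Veech term, and only the local term survives in the limit. The passage from invariant measures to closed orbits uses the ending lamination theorem.

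Several steps have precedents. Clay \cite{Cl} used Brown measures to study the $L^2$-torsion of free-by-cyclic groups. Our function $u$ is a Fuglede--Kadison version of the Fredholm determinant of Takhtajan and Teo \cite{TT}. Its first variation has the same form as that of the renormalized volume \cite{KS}, which is what \cite{KM} and \cite{BB} integrate along the axis of $\varphi$. The Laplacian argument in \S\,\ref{s4} is due to Kontsevich and Forni \cite{Ko,Fo}. The proof of \eqref{e3} uses no determinants. It applies Perelman's volume comparison in the manner of \cite{AST}. I know no reference for the constant $\pi$, but claim no novelty for the use of scalar curvature in this problem.

\section{Determinant and Hodge norm}\label{s2}

Until \S\,\ref{s6} the surface $S$ is closed of genus $g\ge2$. Let $\Gamma=\pi_1S$. Let $\Th$ be Teichm\"uller space and $d_{\Th}$ the Teichm\"uller distance, so that the extremal map has dilatation $e^{2d_{\Th}}$.

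Consider either the universal cover of $S$ or a finite regular cover. We write $\tr$ for the von~Neumann trace with respect to the deck group. For a finite cover it is the ordinary trace divided by the degree. The Fuglede--Kadison determinant is given by $\log\det A=\tr\log|A|$. It is multiplicative, and for a triangular operator it is the product of the determinants of the diagonal entries \cite[1.8]{Bn}.

Let $H$ be the space of closed complex $L^2$ one-forms on the cover, modulo the closure of $dC_c^\infty$. Its dimension is $2g-2$ for the universal cover and $2g-2+2/n$ for a cover of degree $n$. The space $H$ does not change if the conformal structure is altered by a Beltrami coefficient. Quasiconformal maps homotopic to the identity act trivially on it. On the universal cover this is because a class is determined by the boundary values of a primitive \cite{NS}.

For $X\in\Th$ every $v\in H$ has a unique harmonic representative $a\,dz+b\,d\bar z$, with $a$ and $\bar b$ holomorphic. It minimizes the $L^2$-norm in its class. Set
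\[
\|v\|_X^2=\int(|a|^2+|b|^2)\,dx\,dy\;,\qquad N_X(v)=\int|b|^2\,dx\,dy\;.
\]
The Hermitian intersection form $I(v)=\int(|a|^2-|b|^2)\,dx\,dy$ is independent of $X$, and $2N_X=\|\cdot\|_X^2-I$. Let $W_X\subset H$ be the subspace of antiholomorphic classes, where $a=0$.

For $X,Y\in\Th$ let $r=r(X,Y)$ be the selfadjoint operator on $(H,\|\cdot\|_Y)$ with $\|v\|_X^2=\langle e^{2r}v,v\rangle_Y$. It commutes with the deck group, and $\|r\|\le d_{\Th}(X,Y)$. We define
\begin{equation}\label{e4}
u(X,Y)=\tfrac12\tr\log\cosh r(X,Y)\;.
\end{equation}
This function is symmetric, since $r(Y,X)=-r(X,Y)$. It is invariant under the mapping class group if the cover is characteristic.

\begin{prop}\label{t1}
Write $r^+$ for the positive part of $r$. Then
\begin{equation}\label{e5}
0\le\tr r^+-u(X,Y)\le g\log2\;.
\end{equation}
The operator $\cosh^2r$ preserves $W_Y$. For $v\in W_Y$ we have $N_X(v)=\langle\cosh^2r\,v,v\rangle_Y$, and
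\begin{equation}\label{e6}
u(X,Y)=\tfrac12\log\det(\cosh^2r\,|\,W_Y)\;.
\end{equation}
\end{prop}

\begin{proof}
Let $J_X$ be $1$ on the holomorphic and $-1$ on the antiholomorphic classes of $X$. From $I(v)=\langle J_Xv,v\rangle_X=\langle J_Yv,v\rangle_Y$ we get $J_X=e^{-2r}J_Y$. Since $J_X^2=1$, this gives $J_YrJ_Y=-r$. Hence the spectral distribution of $r$ is symmetric and $\tr r^+=\frac12\tr|r|$. Now \eqref{e5} follows from $0\le|x|-\log\cosh x\le\log2$.

Even functions of $r$ preserve $W_Y$, and odd functions map it into its orthogonal complement. So for $v\in W_Y$,
\[
2N_X(v)=\langle(e^{2r}+1)v,v\rangle_Y=\langle(\cosh2r+1)v,v\rangle_Y\;.
\]
Complex conjugation commutes with $r$ and exchanges $W_Y$ with its complement. Thus the trace of $\log\cosh r$ on $W_Y$ is half its trace on $H$, which is \eqref{e6}.
\end{proof}

From now on $H$ and $u$ refer to the universal cover unless we say otherwise. Let $\varphi$ be pseudo-Anosov and write $G=\pi_1M_\varphi=\Gamma\rtimes_{\varphi_*}\Z$. Let $V$ be a finitely generated Hilbert $\Gamma$-module and $A$ a bounded operator on $V$ with $A\gamma=\varphi_*(\gamma)A$ for $\gamma\in\Gamma$. The induced Hilbert $G$-module is $\ell^2(\Z,V)$, where $\gamma$ acts on the $m$-th component as $\varphi_*^m(\gamma)$ and $\Z$ acts by shifts. The operator
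\[
(AU\,v)_m=Av_{m-1}
\]
commutes with $G$. In this setting Deninger's formula takes the following form, and his rotation argument applies directly. Compare also \cite{Cl}.

\begin{prop}\label{t2}
We have $\log\det(1-AU)=\lim_{n\to\infty}\frac1n\tr\log^+|A^n|$. In particular $1-AU$ is injective and has positive determinant.
\end{prop}

\begin{proof}
For $|\zeta|=1$, multiply the $m$-th component by $\zeta^m$. Conjugation with this unitary is a trace preserving automorphism of the commutant of $G$, and it sends $AU$ to $\zeta AU$. The Brown measure $\beta$ of $AU$ is therefore rotation invariant. By Jensen's formula,
\[
\log\det(1-AU)=\int\log|1-z|\,d\beta(z)=\int\log^+|z|\,d\beta(z)\;.
\]
The commutant is a II$_1$-factor, because the nontrivial conjugacy classes of $G$ are infinite. By \cite[Theorem 8.1]{HS}, for any $T$ in a II$_1$-factor the operators $|T^n|^{1/n}$ converge strongly, and the distribution of the limit is the image of the Brown measure under $z\mapsto|z|$. Finally, $|(AU)^n|$ acts on every component as $|A^n|$.
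\end{proof}

\begin{theorem}\label{t3}
For every pseudo-Anosov class $\varphi$ and every $X\in\Th$,
\begin{equation}\label{e7}
\vol M_\varphi=6\pi\lim_{n\to\infty}\frac1n\,u(\varphi^nX,X)\;.
\end{equation}
\end{theorem}

\begin{proof}
Triangulate $S$ and let $C^0\xrightarrow{\delta_0}C^1\xrightarrow{\delta_1}C^2$ be the $\ell^2$-cochain complex of the universal cover. A cellular map homotopic to $\varphi$ induces operators $A_i$ on $C^i$ as above. Up to a shift of degree, the $\ell^2$-cochain complex of the universal cover of its mapping torus is the cone of $1-A_\bullet U$. The $L^2$-torsion of $M_\varphi$ equals $-\vol M_\varphi/6\pi$ by \cite{LS}. Computing it from the cone \cite[Lemma 3.41]{Lu}, which proposition \ref{t2} permits, gives
\[
\frac{\vol M_\varphi}{6\pi}=\log\frac{\det(1-A_1U)}{\det(1-A_0U)\det(1-A_2U)}\;.
\]
Since $\Gamma$ is not amenable, $\delta_0$ is bounded below. The same holds for $\delta_1^*$, as one sees from the dual graph. Hence
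\[
0\subset\delta_0(C^0)\subset\ker\delta_1\subset C^1
\]
is an $A_1$-invariant flag of closed subspaces. Its graded pieces are boundedly isomorphic to $C^0$, $H$ and $C^2$, compatibly with the action of $\varphi$. For the middle piece this is the $L^2$ de Rham theorem \cite[Theorem 1.59]{Lu}. Since $1-A_1U$ is triangular for this flag, we obtain
\[
\vol M_\varphi=6\pi\log\det(1-AU)\;,
\]
where $A$ is the action of a lift of $\varphi$ on $H$. Give $H$ the norm $\|\cdot\|_X$. Then $|A^n|=\exp r(\varphi^{\pm n}X,X)$, with a sign that does not matter because $u$ is symmetric and invariant. Proposition \ref{t2} and \eqref{e5} finish the proof.
\end{proof}

\section{The first variation}\label{s3}

Write $X=\D/\Gamma$, where $\D$ is the unit disc, and let $j(z)=1/\bar z$. For $Y\in\Th$, simultaneous uniformization gives a quasiconformal map $f$ of the sphere with the following properties. It fixes $\infty$ and conjugates $\Gamma$ to a quasi-Fuchsian group. It is conformal on $\D$, and $f\circ j$ is anticonformal on $\D$ for the structure $Y$. The Schwarzian derivative of $f|_{\D}$ is a holomorphic quadratic differential $\Sh(X,Y)$ on $X$. It depends continuously on $X$ and $Y$. By the Kraus--Nehari bound its pointwise hyperbolic norm is at most $3/2$.

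\begin{prop}\label{t4}
Let $\mu$ be a bounded Beltrami differential on $X$, and let $X_t$ have Beltrami coefficient $t\mu+O(t^2)$ in $L^\infty$. Then
\begin{equation}\label{e8}
\frac{d}{dt}\Big|_{t=0}u(X_t,Y)=\frac1{6\pi}\re\int_X\mu\,\Sh(X,Y)\,dx\,dy\;.
\end{equation}
\end{prop}

\begin{proof}
Let $B\subset L^2(\D)$ be the space of antiholomorphic functions and $P$ the projection onto it. The Grunsky kernel
\[
L(z,\zeta)=\frac1\pi\Big(\frac{f'(z)f'(\zeta)}{(f(z)-f(\zeta))^2}-\frac1{(z-\zeta)^2}\Big)
\]
is holomorphic on $\D\times\D$, and $L(z,z)=\Sh(X,Y)(z)/6\pi$. For $b\in B$ put $Zb(z)=-\int_{\D}L(z,\zeta)b(\zeta)\,dA(\zeta)$, where $dA$ is Lebesgue measure.

\begin{claim}
The $X$-harmonic representatives of the classes in $W_Y$ are exactly the forms $Zb\,dz+b\,d\bar z$ with $b\in B$.
\end{claim}

\noindent{\bf Proof of the claim}
Push $b\,d\bar z$ forward to $f(\D)$ and extend it by zero to an $L^2$ form $\tilde b\,d\bar w$ on $\C$. Its Cauchy transform $h$ satisfies $\partial h/\partial\bar w=\tilde b$, and $\partial h/\partial w$ is the Beurling transform of $\tilde b$. So $h$ has finite Dirichlet integral, is harmonic on $f(\D)$, and is holomorphic on the other side of the quasicircle. The functions $h\circ f$ and $h\circ f\circ j$ on $\D$ have finite Dirichlet integral and the same boundary values. Their differentials thus define the same class in $H$. The second function is antiholomorphic for $Y$, so this class lies in $W_Y$. The first is harmonic for $X$, with differential $a\,dz+b\,d\bar z$, where
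\[
a(z)=-\frac1\pi\,\mathrm{p.v.}\!\int_{\D}\frac{f'(z)f'(\zeta)}{(f(z)-f(\zeta))^2}\,b(\zeta)\,dA(\zeta)\;.
\]
For $f=\mathrm{id}$ this integral vanishes, as one checks on $b=\bar\zeta^n$. Hence $a=Zb$. By proposition \ref{t1} we have $N_X(v)\ge\|v\|_Y^2$ on $W_Y$, so a class in $W_Y$ is determined by $b$. This proves the claim.

\medskip
For the structure with Beltrami coefficient $\eta$, the squared norm of a form $a\,dz+b\,d\bar z$ is
\[
\int\frac{|a-\bar\eta b|^2+|b-\eta a|^2}{1-|\eta|^2}\,dx\,dy\;.
\]
The harmonic representative of $v$ minimizes the norm at $t=0$, so changing the representative has an effect of second order only. Since $I$ is independent of $t$, we get
\[
N_{X_t}(v)=N_X(v)-2t\re\int\mu\,a\bar b\,dx\,dy+O(t^2)\|v\|_X^2\;,
\]
uniformly in $v$. By the claim, $v\mapsto b$ is an equivariant isometry from $(W_Y,N_X)$ onto $B$. Under it $N_{X_t}$ becomes the form of the operator $1-2t\re(P\mu Z)+O(t^2)$. By \eqref{e6} and the multiplicativity of the determinant, the left side of \eqref{e8} is
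\[
-\re\tr(P\mu Z)=-\re\tr(\mu ZP)\;.
\]
The last trace is the ordinary trace of $(1_E\,\mu Z P)(P\,1_E)$, where $E$ is a fundamental domain of $\Gamma$. Both factors are Hilbert--Schmidt operators. By the reproducing property of the kernel of $P$, this trace is $-\int_E\mu(z)L(z,z)\,dA(z)$.
\end{proof}

Let $\Qh$ be the moduli space of holomorphic quadratic differentials of area one, and $X_q$ the surface underlying $q$. The group $\SL_2(\R)$ acts on $\Qh$, and $a_t=\mathrm{diag}(e^t,e^{-t})$ is the Teichm\"uller flow. In expressions such as $u(X_{a_tq},X_q)$ we lift $q$ to Teichm\"uller space; the result does not depend on the lift. The surface $X_{a_tq}$ has Beltrami coefficient $\tanh(t)\,\bar q/|q|$ on $X_q$. For $s\ge0$ set
\[
F_s(q)=\frac1{6\pi}\re\int_{X_q}\frac{\bar q}{|q|}\,\Sh(X_q,X_{a_{-s}q})\,dx\,dy\;.
\]
This is a continuous function of $(s,q)$, and $|F_s|\le g-1$ by the Kraus--Nehari bound. Proposition \ref{t4} gives
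\begin{equation}\label{e9}
u(X_{a_Tq},X_q)=\int_0^TF_s(a_sq)\,ds\;.
\end{equation}
As a check on the constants, \eqref{e7}, \eqref{e9} and $|F_s|\le g-1$ give back the bound $3\pi|\chi(S)|$ of \cite{KM} and \cite{BB}.

\section{Finite covers and invariant measures}\label{s4}

Choose characteristic subgroups $\Gamma_1\supset\Gamma_2\supset\ldots$ of $\Gamma$, of finite index $n_k$ and with trivial intersection. Let $S_k$ be the corresponding covers and $u_k$ the function \eqref{e4} for $S_k$. Note that
\begin{equation}\label{e10}
0\le u_k(X,Y)\le g\log\cosh d_{\Th}(X,Y)\;.
\end{equation}
The next proposition is of the same kind as L\"uck's approximation theorem. Small eigenvalues cause no difficulty, because $\cosh^2r\ge1$.

\begin{prop}\label{t5}
For all $X,Y\in\Th$ we have $u_k(X,Y)\to u(X,Y)$.
\end{prop}

\begin{proof}
Represent $X$ and $Y$ by smooth hyperbolic metrics. On any of the covers, let $P_X$ be the $X$-orthogonal projection of the $L^2$ one-forms onto the $X$-antiholomorphic ones, and define $P_Y$ in the same way. Let $\iota$ be the bundle endomorphism with $\langle\cdot,\cdot\rangle_X=\langle\iota\,\cdot,\cdot\rangle_Y$. By proposition \ref{t1}, the operator $\cosh^2r$ on $W_Y$ is the restriction of $P_Y\iota P_X$. Its spectrum lies in $[1,\cosh^2d_{\Th}(X,Y)]$ for every cover. By \eqref{e6} and polynomial approximation of the logarithm, it suffices to prove convergence of $\tr(P_Y\iota P_X)^m$ for each $m\ge1$.

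Let $\psi$ be an even Schwartz function with $0\le\psi\le1=\psi(0)$ whose Fourier transform has compact support. For $R\ge1$ put $K_X=\psi(R\sqrt{\square_X})$, where $\square_X$ is the Hodge Laplacian on $(0,1)$-forms, and extend it by zero on $(1,0)$-forms. Define $K_Y$ likewise. These operators have norm at most one, smooth kernels and finite propagation. The injectivity radius of $S_k$ tends to infinity. So for fixed $R$ and large $k$, the traces of $K_X$, $K_Y$ and $(K_Y\iota K_X)^m$ on $S_k$ equal those on the universal cover.

The operator $K_X-P_X$ is positive. The trace of $P_X$ is $g-1+1/n_k$ on $S_k$ and $g-1$ on the universal cover. Hence for large $k$ the trace norm of $K_X-P_X$ on $S_k$ is at most its trace norm on the universal cover. The latter tends to zero as $R\to\infty$, by dominated convergence. The same holds for $Y$. Replacing each $P$ by $K$ therefore changes $\tr(P_Y\iota P_X)^m$ by an arbitrarily small amount, both on the universal cover and on $S_k$ for large $k$.
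\end{proof}

Let $\nu$ be an ergodic $\SL_2(\R)$-invariant probability measure on $\Qh$. It is carried by a single stratum. If $d_j$ are the orders of the zeros, set
\[
c(\nu)=\frac1{24}\sum_j\frac{d_j(d_j+4)}{d_j+2}\;.
\]
Let $\Lambda(\nu)$ be the sum of the positive Lyapunov exponents of $H^1(S,\R)$, with the Hodge norm, along the flow $a_t$. Let $N(q,\ell)$ be the total area of the maximal flat cylinders of $q$ of circumference at most $\ell$. By the Siegel--Veech formula there is a finite constant with $\int N(q,\ell)\,d\nu=\pi\ell^2c_{\rm area}(\nu)$ for all $\ell>0$. Eskin, Kontsevich and Zorich proved
\begin{equation}\label{e11}
\Lambda(\nu)=c(\nu)+\frac{\pi^2}3\,c_{\rm area}(\nu)\;.
\end{equation}
This is \cite[Theorem 1]{EKZ} for squares of abelian differentials and \cite[Theorem 2]{EKZ} otherwise. Their regularity hypotheses hold for every $\nu$ by \cite{EM} and \cite{AMY}, applied to the orientation cover if necessary.

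\begin{theorem}\label{t6}
For all $t\ge0$,
\begin{equation}\label{e12}
\int u(X_{a_tq},X_q)\,d\nu(q)=c(\nu)\log\cosh t\;.
\end{equation}
Consequently $\int F_s\,d\nu=c(\nu)\tanh s$.
\end{theorem}

\begin{proof}
Pull $q$ back to $S_k$ and rescale it to a differential $q_k$ of area one. As $\Gamma_k$ is characteristic, $q\mapsto q_k$ is a well defined equivariant map of moduli spaces. Let $\nu_k$ be the image of $\nu$. It is ergodic, and $c(\nu_k)=n_kc(\nu)$.

\begin{claim}
We have $\int u_k(X_{a_tq},X_q)\,d\nu=n_k^{-1}\Lambda(\nu_k)\log\cosh t$.
\end{claim}

\noindent{\bf Proof of the claim}
Fix a symplectic basis of $H_1(S_k,\Z)$ and let $\Pi(X)$ be the period matrix, which is holomorphic in $X$. By proposition \ref{t1}, $\exp(n_ku_k)$ is the absolute value of the ordinary determinant of the intersection pairing between $W_X$ and $W_Y$, in orthonormal bases. Riemann's bilinear relations give
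\[
n_ku_k(X,Y)=\log\frac{|\det(\Pi(X)-\overline{\Pi(Y)})|}{\sqrt{\det(2\im\Pi(X))\det(2\im\Pi(Y))}}\;.
\]
The logarithm of the numerator is pluriharmonic in $X$. The $\SL_2(\R)$-orbit of $q$ projects to a holomorphic disc in $\Th$, on which $d_{\Th}$ is the metric of curvature $-4$. The Laplacian of $u_k(\cdot,Y)$ along this disc at $X_q$ is thus independent of $Y$. Call it $2\kappa(q)$. Then $\kappa$ is a continuous function on $\Qh$. Taking $Y=X_q$ and using \eqref{e10}, we see that $0\le\kappa\le g$.

Let $m(t)$ be the mean of $u_k(\cdot,X_q)$ over the circle of radius $t$ about $X_q$ in the disc. Let $\bar\kappa(t)$ be the mean of $\kappa$ over the same circle. In polar coordinates $(\sinh(2t)\,m')'=2\sinh(2t)\,\bar\kappa$, so
\[
m(t)=\int_0^t\frac1{\sinh2s}\int_0^s2\sinh(2\sigma)\,\bar\kappa(\sigma)\,d\sigma\,ds\;.
\]
Integrate over $q$. Since $\nu$ is invariant under rotations and under $a_t$, we obtain
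\[
\int u_k(X_{a_tq},X_q)\,d\nu=\Big(\int\kappa\,d\nu\Big)\log\cosh t\;.
\]
Divide by $t$ and let $t\to\infty$. By \eqref{e5}, Oseledets' theorem and dominated convergence, the left side tends to $\Lambda(\nu_k)/n_k$. This identifies $\int\kappa\,d\nu$ and proves the claim.

\begin{claim}
We have $c_{\rm area}(\nu_k)/n_k\to0$.
\end{claim}

\noindent{\bf Proof of the claim}
Let $m_k$ be the least order in $\Gamma/\Gamma_k$ of an essential simple closed curve. There are finitely many such curves up to automorphisms of $\Gamma$. The $\Gamma_k$ are characteristic with trivial intersection, and $\Gamma$ is torsion-free. Hence $m_k\to\infty$.

Every maximal cylinder of $q_k$ covers one of $q$. Take a cylinder of $q$ of circumference $w$. After rescaling, its preimages have the same total area as the cylinder itself, and their circumference is at least $m_kw/\sqrt{n_k}$. Thus
\[
N(q_k,\ell)\le N(q,\ell\sqrt{n_k}/m_k)\;.
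\]
Integrating gives $c_{\rm area}(\nu_k)\le n_kc_{\rm area}(\nu)/m_k^2$, and the claim follows.

\medskip
By \eqref{e11} and the second claim, $\Lambda(\nu_k)/n_k\to c(\nu)$. Now let $k\to\infty$ in the first claim, with $t$ fixed. Proposition \ref{t5} and \eqref{e10} give \eqref{e12}. For the last assertion, integrate \eqref{e9} against $\nu$ and differentiate in $T$.
\end{proof}

\section{Closed orbits}\label{s5}

In general, Lyapunov exponents do not depend continuously on the invariant measure, so theorem \ref{t6} does not yet give the volumes of mapping tori. The following proposition supplies the continuity.

\begin{prop}\label{t7}
If $q\in\Qh$ has no horizontal saddle connection, then $F_s(q')$ converges as $q'\to q$ and $s\to\infty$.
\end{prop}

\begin{proof}
We work in Teichm\"uller space. Let $q_k\to q$ and $s_k\to\infty$, and put $X_k=X_{q_k}$ and $Y_k=X_{a_{-s_k}q_k}$. It suffices to show that $\Sh(X_k,Y_k)$ converges to a differential which depends only on $q$. By the Kraus--Nehari bound the sequence is relatively compact, so we may pass to a subsequence and consider its limit.

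This limit is the Schwarzian of a univalent function $f$ on the universal cover $\D$ of $X_q$. Its holonomy $\rho$ is an algebraic limit of the quasi-Fuchsian representations $\rho_k$ attached to $(X_k,Y_k)$. So $\rho$ is discrete and faithful, and $f(\D)$ is an invariant component of its domain of discontinuity, with quotient $X_q$; see \cite{Be}.

By Brock's theorem \cite{Br}, the length of closed geodesics extends to a continuous function $\len(\rho,\xi)$ of a discrete faithful representation and a measured lamination. It vanishes only if no component of $\xi$ is realized in the hyperbolic manifold of $\rho$. Let $\xi(q)$ be the horizontal measured lamination of $q$, which is continuous in $q$. The extremal length of $\xi(q_k)$ on $Y_k$ is $e^{-2s_k}$. By Bers' inequality \cite{Be} and the definition of extremal length,
\[
\len(\rho_k,\xi(q_k))\le2\len_{Y_k}\xi(q_k)\le2\sqrt{2\pi|\chi(S)|}\;e^{-s_k}\;.
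\]
Hence $\len(\rho,\xi(q))=0$, and $\xi(q)$ is not realized.

Our assumption implies that $\xi(q)$ is minimal and filling. By the work of Thurston and Bonahon \cite{Bo}, an unrealized lamination of this kind is an ending lamination, and there are then no parabolics. The end invariants of $\rho$ are therefore $X_q$ and the support of $\xi(q)$. By the ending lamination theorem \cite{BCM} they determine $\rho$ up to conjugacy. This determines $f$ up to a M\"obius transformation, and hence its Schwarzian.
\end{proof}

A pseudo-Anosov class $\varphi$ determines a periodic orbit $q_\varphi(t)$ of the flow, with period $\log\lambda(\varphi)$. For a finite nonempty family $\Phi$ of such classes, define a probability measure $\nu_\Phi$ and a number $v(\Phi)$ by
\[
\int h\,d\nu_\Phi=\frac{\sum_{\varphi\in\Phi}\int_0^{\log\lambda(\varphi)}h(q_\varphi(t))\,dt}{\sum_{\varphi\in\Phi}\log\lambda(\varphi)}\;,\qquad
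v(\Phi)=\frac{\sum_{\varphi\in\Phi}\vol M_\varphi}{\sum_{\varphi\in\Phi}\log\lambda(\varphi)}\;.
\]
We say that families $\Phi_k$ \emph{equidistribute} to $\nu$ if $\int h\,d\nu_{\Phi_k}\to\int h\,d\nu$ for all bounded continuous $h$. The families may consist of single classes.

\begin{theorem}\label{t8}
Let $S$ be closed and let $\nu$ be an ergodic $\SL_2(\R)$-invariant probability measure on $\Qh$. If the $\Phi_k$ equidistribute to $\nu$, then
\[
\lim_{k\to\infty}v(\Phi_k)=6\pi\,c(\nu)=\frac\pi4\sum_j\frac{d_j(d_j+4)}{d_j+2}\;.
\]
\end{theorem}

\begin{proof}
Let $F^+(q)$ and $F^-(q)$ be the upper and lower limits of $F_s(q')$ as $q'\to q$ and $s\to\infty$. Both functions are bounded. The first is upper and the second is lower semicontinuous. With $\ell=\log\lambda(\varphi)$, formulas \eqref{e7} and \eqref{e9} give
\[
\frac{\vol M_\varphi}{6\pi}=\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}\int_0^\ell F_{t+i\ell}(q_\varphi(t))\,dt\;.
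\]
Applying Fatou's lemma and summing over $\varphi$, we find
\begin{equation}\label{e13}
\int F^-\,d\nu_\Phi\le\frac{v(\Phi)}{6\pi}\le\int F^+\,d\nu_\Phi\;.
\end{equation}
Each $q$ has saddle connections in only countably many directions, and $\nu$ is rotation invariant. By proposition \ref{t7} we therefore have $F^+=F^-=\lim_sF_s$ almost everywhere for $\nu$. By theorem \ref{t6} and dominated convergence, $\int F^\pm d\nu=c(\nu)$. Semicontinuity now gives
\[
\limsup_k\int F^+d\nu_{\Phi_k}\le c(\nu)\le\liminf_k\int F^-d\nu_{\Phi_k}\;,
\]
and the theorem follows from \eqref{e13}.
\end{proof}

\section{Punctures, counting and an upper bound}\label{s6}

Now let $S$ be of finite type with $\chi(S)<0$. Quadratic differentials may have simple poles at the punctures. We reduce to the closed case by filling in the punctures of a cover.

Suppose that $S$ has punctures, and fix $m\ge7$. Since $\pi_1S$ is residually finite, there is a finite characteristic cover $S'\to S$, of degree $n$ say, whose local degrees $m_i$ at the punctures are all at least $m$. Let $\hat S$ be the closed surface obtained by filling in the punctures of $S'$. A differential of order $e_i$ at the $i$-th puncture pulls back to a holomorphic differential with $n/m_i$ zeros of order $m_i(e_i+2)-2$ over that puncture. A pseudo-Anosov class $\varphi$ lifts to $S'$ and extends to a pseudo-Anosov class $\hat\varphi$ of $\hat S$ with the same dilatation.

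\begin{prop}\label{t9}
For every $\varphi$,
\[
\big(1-(2\pi/m)^2\big)^{3/2}\,n\vol M_\varphi\le\vol M_{\hat\varphi}\le n\vol M_\varphi\;.
\]
\end{prop}

\begin{proof}
By Shimizu's lemma, $M_\varphi$ has disjoint cusp neighbourhoods on whose boundary tori all essential loops have length at least one. Lift them to the mapping torus $M'$ of the lift of $\varphi$ to $S'$, which has volume $n\vol M_\varphi$. The manifold $M_{\hat\varphi}$ is the Dehn filling of $M'$ along the boundary slopes of the fibre, and these have length at least $m$. Dehn filling decreases volume, by Thurston's theorem. By \cite[Theorem 1.1]{FKP}, filling along slopes of length at least $m>2\pi$ multiplies the volume by a factor of at least $(1-(2\pi/m)^2)^{3/2}$.
\end{proof}

\begin{theorem}\label{t10}
Let $\nu$ be an ergodic $\SL_2(\R)$-invariant probability measure on a stratum with zeros of orders $d_j$ in $S$ and orders $e_i\ge-1$ at the punctures. If the $\Phi_k$ equidistribute to $\nu$, then $v(\Phi_k)$ converges to the right side of \eqref{e2}.
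\end{theorem}

\begin{proof}
Pull-back to $\hat S$, followed by rescaling, is a continuous equivariant map of moduli spaces. So the lifted families $\hat\Phi_k$ equidistribute to the image of $\nu$. We have $d(d+4)/(d+2)=(d+2)-4/(d+2)$. Hence theorem \ref{t8} gives
\[
\lim_{k\to\infty}\frac{v(\hat\Phi_k)}n=\frac\pi4\Big(\sum_j\frac{d_j(d_j+4)}{d_j+2}+\sum_i\Big(e_i+2-\frac4{m_i^2(e_i+2)}\Big)\Big)\;.
\]
The estimate of proposition \ref{t9} is uniform in $\varphi$. Apply it and let $m\to\infty$.
\end{proof}

Two mapping classes which translate along the same axis have a common power. The ratio $\vol M_\varphi/\log\lambda(\varphi)$ therefore depends only on the closed orbit.

\begin{cor}\label{t11}
Let $S$ be closed, let $\mathcal C$ be a component of a stratum of $\Qh$ with zeros of orders $d_j$, and let $\varepsilon>0$. Among the closed orbits in $\mathcal C$ of length at most $R$, the proportion with
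\[
\Big|\frac{\vol M_\varphi}{\log\lambda(\varphi)}-\frac\pi4\sum_j\frac{d_j(d_j+4)}{d_j+2}\Big|>\varepsilon
\]
tends to zero as $R\to\infty$. The same holds among all closed geodesics of moduli space, with the constant $5\pi(g-1)/3$.
\end{cor}

\begin{proof}
By \cite{EMR} and \cite{Ha}, the number of closed orbits in $\mathcal C$ of length at most $R$ is asymptotic to $e^{hR}/hR$. Here $h$ is the complex dimension of the stratum before the area is normalized. Moreover these orbits together equidistribute to the Masur--Veech measure $\nu$ of $\mathcal C$, which is ergodic for the flow.

Suppose that along some sequence of $R$ the ratio exceeds $6\pi c(\nu)+\varepsilon$ for a fixed positive proportion of the orbits. Almost all orbits have length at least $R/2$, so these exceptional orbits carry a fixed positive proportion of the total length. Their measures $\nu_\Phi$ are then tight, and every limit is a flow invariant probability measure bounded by a multiple of $\nu$. By ergodicity it equals $\nu$. This contradicts theorem \ref{t8}. Ratios below $6\pi c(\nu)-\varepsilon$ are treated in the same way.

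There are finitely many components of strata, and the principal stratum has the largest $h$. It therefore contains almost all closed geodesics. It has $4g-4$ simple zeros, and $\frac\pi4\cdot\frac53\,(4g-4)=\frac{5\pi}3(g-1)$.
\end{proof}

For a closed surface the typical ratio is thus $\frac{5\pi}6|\chi(S)|$. No mapping class exceeds this by more than a factor $6/5$.

\begin{theorem}\label{t12}
For every pseudo-Anosov class $\varphi$ on a surface $S$ of finite type,
\[
\vol M_\varphi\le\pi\,|\chi(S)|\log\lambda(\varphi)\;.
\]
\end{theorem}

\begin{proof}
We have $|\chi(\hat S)|\le n|\chi(S)|$. By proposition \ref{t9}, with $m\to\infty$, we may therefore assume that $S$ is closed. We use Perelman's theorem that a metric of scalar curvature at least $-6$ on a closed hyperbolic $3$-manifold has at least the hyperbolic volume; see \cite{AST}.

Put $\ell=\log\lambda(\varphi)$ and $\alpha=2\pi|\chi(S)|$. The Teichm\"uller axis of $\varphi$, parametrized by length, is a smooth path in $\Th$. Lift it to a smooth path $h_t$ of hyperbolic metrics such that $\dot h_t$ is trace free and divergence free. Such a lift is unique given $h_0$. Hence $h_{t+\ell}$ is the pull-back of $h_t$ by a fixed diffeomorphism in the class of $\varphi^{\pm1}$.

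The tensor $\dot h_t$ corresponds to the harmonic Beltrami differential $\mu_t$ tangent to the axis, and $h_t^{-1}\dot h_t$ has eigenvalues $\pm2|\mu_t|$. Since $\mu_t$ is the orthogonal projection of a differential of absolute value one, we have $\int|\mu_t|^2\le\alpha$. Here and below, integrals over $S$, gradients and the Laplacian $\Delta\le0$ refer to $h_t$.

For $\varepsilon>0$ and each $t$, solve
\begin{equation}\label{e14}
w-2\Delta w=\frac{|\mu_t|^2+\varepsilon}{w}\;,\qquad w>0\;.
\end{equation}
Small positive constants are subsolutions and large constants are supersolutions, so a solution exists. It is unique by the maximum principle. It is smooth in $t$ because the linearized operator is invertible. Thus
\[
\tfrac12h_t+w^2dt^2
\]
defines a smooth metric on $M_\varphi$. The fibres have scalar curvature $-4$, Laplacian $2\Delta$ and principal curvatures $\pm|\mu_t|/w$. In particular they are minimal, and the scalar curvature of the metric is
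\[
-4-\frac{2|\mu_t|^2}{w^2}-\frac{4\Delta w}w=-6+\frac{2\varepsilon}{w^2}\;.
\]
Multiplying \eqref{e14} by $w$ and integrating gives $\int(w^2+2|\nabla w|^2)\le(1+\varepsilon)\alpha$. By the Cauchy--Schwarz inequality, $\int w\le\alpha\sqrt{1+\varepsilon}$. Therefore
\[
\vol M_\varphi\le\frac12\int_0^\ell\!\!\int_Sw\,dt\le\frac12\,\alpha\,\ell\sqrt{1+\varepsilon}\;,
\]
and we let $\varepsilon\to0$.
\end{proof}

\noindent{\bf Remarks}
{\bf 1} Theorem \ref{t8} gives a three-dimensional meaning to the local term in \eqref{e11}: it is the growth rate of $\vol/6\pi$. The Siegel--Veech term is the amount by which the sum of the positive exponents on ordinary cohomology exceeds that rate.\\
{\bf 2} For the once-punctured torus the closed orbits are the closed geodesics of the modular surface. By Duke's theorem, in the form given in \cite{ELMV}, those of a positive fundamental discriminant $D$ equidistribute as $D\to\infty$. By the class number formula their values of $\log\lambda$ add up to $\sqrt D\,L(1,\chi_D)$. Theorem \ref{t10} shows that the total volume of the corresponding punctured torus bundles is asymptotic to $\frac\pi2\sqrt D\,L(1,\chi_D)$.\\
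{\bf 3} The $\SL_2(\R)$-invariance of $\nu$ is essential in theorem \ref{t6}. Our argument does not compute the constant of \cite{V} for a general random walk.

\end{document}
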